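\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{xspace,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\HD}{d_H}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\lcsk}{\mathrm{LCS}_{k}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\CP}{\textsf{Closest Pair}\xspace}
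\newcommand{\OV}{\textsf{Orthogonal Vectors}\xspace}
\newcommand{\ALCS}{\textsf{LCS with Approximately $k$ Mismatches}\xspace}
\newcommand{\ARep}{\textsf{Longest Repeat with Approximately $k$ Mismatches}\xspace}

\title{Closest pair and longest repeat with $k$ mismatches:\\ From polynomial to logarithmic loss in the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The closest pair problem asks for two out of $n$ given points of $\R^d$ at the smallest Euclidean distance. For $d = c\log n$, we solve it exactly in randomised time $n^{2-1/\Oh(\log c)}$. Consequently, a $(1+\eps)$-approximate closest pair can be found in time $n^{2-\Omega(1/\log(1/\eps))}$ after dimension reduction. The savings in the exponent known so far, due to Alman, Chan, and Williams, were about $c^{-1/2}$ (for binary vectors) and $\eps^{1/3}$, respectively. The new bound carries over to the longest repeat with approximately $k$ mismatches, and to the longest common substring with approximately $k$ mismatches of two strings that are not highly repetitive. Our main tool is a dimension-free inverse theorem: if the $L_j$ and $L_{2j}$ norms of the inner products in a set of vectors nearly coincide, then a single direction accounts for a constant fraction of these norms.
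\end{abstract}

\section{Introduction}\label{sec:intro}
Many tasks in sequence comparison come down to finding two long fragments that differ in few positions. For strings $X,Y$, let $\lcsk(X,Y)$ be the largest $\ell$ for which some length-$\ell$ substrings of $X$ and of $Y$ are at Hamming distance at most $k$. No strongly subquadratic algorithm is known to compute this value for general $k$, which led Kociumaka, Radoszewski, and Starikovskaya~\cite{KRS} to relax the number of mismatches.

\begin{problem}[\ALCS]\label{pr:lcs}
The input consists of strings $X,Y$ with $|X|,|Y|\le n$, an integer $k\ge1$, and $\eps>0$. Find a substring of $X$ and a substring of $Y$ that have the same length $\ell\ge\lcsk(X,Y)$ and are at Hamming distance at most $(1+\eps)k$.
\end{problem}

In the one-string version, \ARep, both substrings come from $X$ and must start at different positions; the same restriction applies in the definition of the optimal length.

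Gourdel, Kociumaka, Radoszewski, and Starikovskaya~\cite{GKRS} solved Problem~\ref{pr:lcs} in time $n^{1+1/(1+2\eps)+o(1)}$ for constant-size alphabets. For small $\eps$, the exponent is $2-\Theta(\eps)$, so the advantage over the quadratic algorithm is lost quickly as the accuracy grows. Their work also shows where the difficulty lies. Once $\ell$ is fixed and the substrings are replaced with short sketches, one is left with searching for a close pair of points in dimension $\Oh(\eps^{-2}\log n)$. For a single string, this is the classic \CP problem: among $n$ points of $\R^d$, find two at the smallest Euclidean distance. For two strings, it is the bichromatic variant of this problem.

\CP can be solved in $2^{\Oh(d)}n\log n$ time~\cite{BS}, which does not help if $d=c\log n$ for a large constant $c$. For binary vectors of this dimension, Alman and Williams~\cite{AW} obtained time $n^{2-1/\Oh(c\log^2c)}$, and Alman, Chan, and Williams~\cite{ACW} increased the saving in the exponent to $c^{-1/2}/\log^{\Oh(1)}c$. For $(1+\eps)$-approximation, locality-sensitive hashing saves $\Theta(\eps)$ in the exponent~\cite{IM,AR}. Valiant~\cite{Valiant} improved this to $\Omega(\eps^{1/2})$, and the best published saving we know of is $\eps^{1/3}/\log^{\Oh(1)}(1/\eps)$~\cite{ACW,ACW20}. Karthik and Manurangsi~\cite{KM} asked how far the dependence on $\eps$ can be improved. We improve the dependence on both $c$ and $\eps$ exponentially. Throughout, $\tOh$ hides factors polylogarithmic in $n$.

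\begin{theorem}\label{th:cp}
Given $n$ points in $\R^d$, one can find with high probability:
\begin{enumerate}[1)]
\item An exact closest pair in $\tOh(d\cdot n^{2-\delta})$ time, where $\delta=\Omega(1/\log(2+d/\log n))$;
\item A $(1+\eps)$-approximate closest pair in $\tOh(\eps^{-2}(dn+n^{2-\Omega(1/\log(1/\eps))}))$ time, for any $\eps\in(0,\frac12]$.
\end{enumerate}
\end{theorem}

The first bound allows arbitrary real coordinates and assumes no gap between the smallest distance and the remaining ones. Its proof also shows that only $\Oh(n^{2-\delta})$ pairs can attain the smallest distance. For strings, we obtain the following.

\begin{theorem}\label{th:strings}
Let $\eps\in(0,\frac12]$. Over any alphabet, the following problems can be solved with high probability in $\tOh(\eps^{-2}n^{2-\Omega(1/\log(1/\eps))})$ time:
\begin{enumerate}[1)]
\item \ARep;
\item \ALCS, provided that at most $n^{2-\beta}$ pairs of positions, both in $X$ or both in $Y$, start substrings of length $\lcsk(X,Y)$ at Hamming distance at most $(1+\eps)k$. Here $\beta\in(0,1]$ is any fixed constant, and the constant in the exponent depends on it.
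\end{enumerate}
\end{theorem}

For $\eps=1/(k+1)$ the answers are exact, and the time is $\tOh(k^2n^{2-\Omega(1/\log(k+1))})$. This equals $n^{2-\Omega(1/\log\log n)}$ for every polylogarithmic $k$, whereas the bound $k^{1.5}n^2/2^{\Omega(\sqrt{(\log n)/k})}$ of Abboud, Williams, and Yu~\cite{AWY} saves nothing for $k\ge\log n$.

The algorithms of~\cite{AW,ACW,ACW20,Valiant} work equally well for the bichromatic problem. Ours exploits a feature of the monochromatic one: at the scale of the answer, the points form a sphere packing. This is the reason for the assumption in the second part of Theorem~\ref{th:strings}, and we do not improve the worst case of Problem~\ref{pr:lcs} for highly repetitive strings. Nor do we decide whether a single exponent below $2$ works for all constant $\eps$, which is the strongest form of the question in~\cite{KM}. Our constants are poor, and we make no claim of practicality.

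The algorithm splits a packing into large clusters and a sparse remainder. In every cluster, a high moment of the inner products around a suitable centre is small. A close pair across two clusters then has an exceptionally large inner product, and matrix multiplication finds such pairs quickly. The difficult part is to construct the clusters. The packing condition bounds all the relevant moments from above, so if one of them is not small, then the sequence of moments must stop growing somewhere. Our inverse theorem (Theorem~\ref{th:inverse}) shows that many points then lean in a common direction. Moving the centre in this direction reduces the excess of the squared radius over that of a large regular simplex by a constant \emph{factor}. Hence, $\Oh(\log c)$ moves suffice.

The exponent in Theorem~\ref{th:cp} has the same form as the one obtained in~\cite{AWY} for \OV, which asks whether two sets of $n$ binary vectors contain a pair, one from each set, with inner product zero. A construction of Karthik and Manurangsi~\cite{KM} relates the two problems.

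\begin{fact}\label{fact:lower}
Let $q$ be a prime with $\log n\le q\le n$. \OV in dimension $q$ reduces, with constant success probability, to $n^{\Oh(\log\log n/\log q)}$ instances of \CP with $2n$ points in $\{0,1\}^{q^3+3q}$, each built in $nq^{\Oh(1)}$ time.
\end{fact}

Taking $\log q\approx(\log n)^{1/3}$, we see that increasing $\delta$ in Theorem~\ref{th:cp} by a factor of $\omega(\log\log n)$ would also improve upon~\cite{AWY}.

\subparagraph*{Related work.}
Conditional lower bounds for approximating the closest pair are $n^{2-\delta}$ in the bichromatic case~\cite{Rubinstein} and $n^{1.5-\delta}$ in the monochromatic case~\cite{KM}, for every $\delta>0$ and a sufficiently small constant $\eps$. They were stated under the Strong Exponential Time Hypothesis, and refutations of the Exponential Time Hypothesis have since been announced (see the account in~\cite{Fischer}). The reductions start from \OV and remain meaningful as such.

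We borrow several ideas. Detecting large inner products by tensor powers, aggregation, and matrix multiplication is due to Valiant~\cite{Valiant}; see also~\cite{KKK}. Recentring dense caps comes from data-dependent hashing~\cite{AR}. Theorem~\ref{th:inverse} is close in spirit to Lata{\l}a's estimates for Gaussian chaoses~\cite{Latala}, whose constants depend on the degree, and to the product test of Harrow and Montanaro~\cite{HM}, which in our setting accepts with exponentially small probability. Its proof conditions on a small fraction of the variables, as in correlation rounding~\cite{BRS} and in the entropy decompositions of~\cite{Austin,ELS}. Weighting by products of random linear forms was used in~\cite{BKS} for tensor decomposition.

\section{Preliminaries}\label{sec:prelim}
We write $\log$ for the binary logarithm and $\HD$ for the Hamming distance. We work in the real RAM with uniform and Gaussian random numbers; the floor function is applied to data only in the hash functions of Lemma~\ref{lm:sparse}. High probability means $1-n^{-C}$ for an arbitrary constant $C$. Bounds on expected time become worst-case bounds after $\Oh(\log n)$ restarts with a time limit, so we do not distinguish between the two.

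\subparagraph*{Matrix multiplication.}
Coppersmith~\cite{Coppersmith} showed that an $N\times D$ matrix and a $D\times N$ matrix can be multiplied using $N^2\log^{\Oh(1)}N$ arithmetic operations if $D\le N^{1/10}$. By tiling, an $N_1\times D$ matrix and a $D\times N_2$ matrix can be multiplied in $\tOh(N_1N_2)$ time if $D^{10}\le N_1,N_2\le n$.

\subparagraph*{Sketches.}
The next lemma adapts the sketches of~\cite{GKRS} to large alphabets.

\begin{lemma}\label{lm:sketch}
Given $X,Y$, $\ell$, and $\eps\in(0,\frac12]$, one can compute in $\tOh(\eps^{-2}n)$ time a vector $\sk(S)\in\R^d$, $d=\Oh(\eps^{-2}\log n)$, for each length-$\ell$ substring $S$ of $X$ or $Y$, so that with high probability all pairs satisfy $\HD(S,S')\le\norm{\sk(S)-\sk(S')}^2\le(1+\eps)\HD(S,S')$.
\end{lemma}
\begin{proof}
Independently for each coordinate, draw standard Gaussians $g_1,\ldots,g_\ell$ and a uniformly random map $s$ from the characters of $X,Y$ to $\{0,1\}$. The coordinate is $\sum_i g_i\,s(S[i])$, and one convolution per string computes it for all substrings. Let $H=\HD(S,S')$. Given $s$, the difference of the coordinates of $S$ and $S'$ is a centred Gaussian whose variance lies in $[0,H]$ and has expectation $H/2$ over $s$. The squared difference therefore has mean $H/2$ and sub-exponential norm $\Oh(H)$. By Bernstein's inequality, the sum over all coordinates is $(1\pm\eps/3)dH/2$ with high probability. It remains to rescale.
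\end{proof}

\subparagraph*{Moments.}
For a finite set $U\subset\R^d$, let $x,x'$ be independent uniformly random elements of $U$ (possibly equal), and define
\[M_j(U)=\big(\E|\ip{x}{x'}|^j\big)^{1/j},\qquad T_j(U)=\E\,x^{\otimes j}.\]
The value $M_j(U)$ is non-decreasing in $j$. We have $\norm{T_j(U)}^2=\E\ip{x}{x'}^j$, which equals $M_j(U)^j$ for even $j$. For $w,z\in\CC^d$, we write $w\cdot z=\sum_i w_iz_i$, without conjugation.

\begin{observation}\label{obs:cs}
Let $j$ be even, and let $x\in U$ and $y\in V$ be independent and uniform. Then $\E\ip{x}{y}^j\le(M_j(U)M_j(V))^{j/2}$, and $\E|w\cdot x|^j\le M_j(U)^{j/2}$ for every unit vector $w\in\CC^d$.
\end{observation}
\begin{proof}
The two expectations are the inner products of $T_j(U)$ with $T_j(V)$ and with the unit tensor $w^{\otimes j/2}\otimes\bar w^{\otimes j/2}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

A set is \emph{$r$-separated} if every two of its points are at distance at least $r$. We will normalise $r=\sqrt2$, so that a large regular simplex with side $r$ has circumradius close to $1$.

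\begin{lemma}\label{lm:packing}
Let $U\subset\R^d$ be $\sqrt2$-separated, $|U|\ge2$, and let $j\ge2$ be even.
\begin{enumerate}[1)]
\item If $\tau>0$, $\norm{x}^2\le1+\tau$ for all $x\in U$, and $|U|\ge(1+1/\tau)^{j+1}$, then $M_j(U)\le2\tau$.
\item We always have $M_j(U)\ge\frac1{10}(2+d/j)^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=\ip{x}{x'}$ and $p=j+1$. If $x\ne x'$, then $2W=\norm{x}^2+\norm{x'}^2-\norm{x-x'}^2\le2\tau$. Since $p$ is odd and $\E W^p=\norm{T_p(U)}^2\ge0$, we get
\[\E|W|^p\le2\,\E\max\{W,0\}^p\le2\big(\tau^p+(1+\tau)^p/|U|\big)\le4\tau^p.\]
Hence, $M_j(U)\le M_p(U)\le2\tau$.

The second claim is Welch's argument~\cite{Welch}. The positive semidefinite matrix $G=\E\,x^{\otimes j/2}(x^{\otimes j/2})^{\top}$ has squared Frobenius norm $M_j(U)^j$ and rank at most $\binom{d+j/2-1}{j/2}\le(6(2+d/j))^{j/2}$. At most one point of $U$ has $\norm{x}^2<\frac12$, so $\operatorname{tr}G=\E\norm{x}^j\ge\frac12\cdot2^{-j/2}\ge2^{-j}$. The claim follows from $\norm{G}_F^2\ge(\operatorname{tr}G)^2/\operatorname{rank}G$ and $4\sqrt6<10$.
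\end{proof}

\subparagraph*{Relative entropy.}
We denote relative entropy by $\KL(\mu\|\mu')=\E_\mu\ln\frac{d\mu}{d\mu'}$ and mutual information by $I(\cdot\,;\cdot)$. We use the chain rule, convexity of $\KL$, the data processing inequality, and the following two standard inequalities, the second of which holds for any function $\Phi\ge0$; see~\cite{PW}.
\begin{align}
\KL(\mu\|\mu')&\le\E_{\mu'}\big(\tfrac{d\mu}{d\mu'}\big)^2-1,\label{eq:chi}\\
\E_\mu\Phi&\le\KL(\mu\|\mu')+\ln\E_{\mu'}e^{\Phi}.\label{eq:dv}
\end{align}

\section{An inverse theorem for moments}\label{sec:inverse}
By Observation~\ref{obs:cs}, every unit vector $v$ satisfies $\E\ip{v}{x}^j\le M_j(U)^{j/2}$. We now show that if the moments stop growing, then some $v$ comes close to this bound.

\begin{theorem}\label{th:inverse}
There is an absolute constant $\eta>0$ with the following property. Let $U\subset\R^d$ be finite, and let $j$ be a positive multiple of $100$ such that $0<M_{2j}(U)\le(1+\eta)M_j(U)$. Then some unit vector $v\in\R^d$ satisfies
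\[\E_{x\in U}\ip{v}{x}^j\ge\big(M_j(U)/150\big)^{j/2},\]
and such a vector can be found in $2^{\Oh(j)}d\,|U|$ expected time.
\end{theorem}

Let $\gamma$ be the standard Gaussian measure on $\CC^d$, whose density is proportional to $e^{-\norm{z}^2}$, and let $\gamma^j$ be its $j$-fold product. We start with the well-known moment bound for multilinear forms. We need it with the sharp constant.

\begin{lemma}\label{lm:hyper}
If $G:(\CC^d)^j\to\CC$ is multilinear and $p\ge1$ is real, then $\E_{\gamma^j}|G|^{2p}\le\Gamma(1+p)^j(\E_{\gamma^j}|G|^2)^p$.
\end{lemma}
\begin{proof}
Write $G=\sum_{a=1}^dG_a(z_1,\ldots,z_{j-1})\,z_{j,a}$. Given $z_1,\ldots,z_{j-1}$, this is a complex Gaussian of variance $\sum_a|G_a|^2$. By Minkowski's inequality,
\[\E|G|^{2p}=\Gamma(1+p)\,\E\Big(\sum_a|G_a|^2\Big)^p\le\Gamma(1+p)\Big(\sum_a\big(\E|G_a|^{2p}\big)^{1/p}\Big)^p.\]
Since $\sum_a\E|G_a|^2=\E|G|^2$, the claim follows by induction on $j$.
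\end{proof}

Let $\psi=(\ln\Gamma)'(3)=0.9227\ldots$ Fix $h\in(0,1)$ such that $(\ln\Gamma(3)-\ln\Gamma(3-h))/h\ge\psi-0.0002$, and put $\eta=h/10^4$. For the rest of the section, let $U$ and $j$ be as in the theorem, scaled so that $M_j(U)=1$. Then $T=T_j(U)$ is a unit tensor. Define
\[F(z_1,\ldots,z_j)=\E_{x\in U}\prod_{i=1}^j(x\cdot z_i),\qquad Z=\E_{\gamma^j}|F|^4.\]
We have $\E_{\gamma^j}|F|^2=\norm{T}^2=1$, so $1\le Z\le2^j$ by Lemma~\ref{lm:hyper}. The assumption on the moments makes the upper bound nearly tight.

\begin{lemma}\label{lm:Z}
$Z\ge2^je^{-2\eta j}$.
\end{lemma}
\begin{proof}
For $z\sim\gamma$, the matrix $\E(z\otimes z)(z\otimes z)^*$ is twice the orthogonal projection onto the symmetric tensors in $\CC^d\otimes\CC^d$. Therefore, $Z=2^j\norm{\Pi(T\otimes T)}^2$, where $\Pi$ is the orthogonal projection onto the tensors of order $2j$ that are invariant under exchanging the indices $i$ and $j+i$, for each $i\le j$. The tensor $T'=T_{2j}(U)$ is fixed by $\Pi$, and $\norm{T'}=M_{2j}(U)^j\le e^{\eta j}$. Thus,
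\[e^{\eta j}\norm{\Pi(T\otimes T)}\ge\ip{T\otimes T}{T'}=\E_x\ip{T}{x^{\otimes j}}^2\ge\big(\E_x\ip{T}{x^{\otimes j}}\big)^2=1.\qedhere\]
\end{proof}

From now on, we draw $(z_1,\ldots,z_j)$ from the probability measure $\nu$ that has density $|F|^4/Z$ with respect to $\gamma^j$. As $F$ is symmetric, permuting the vectors $z_i$ preserves $\nu$. For each $i$, we have $F=u_i\cdot z_i$, where
\begin{equation}\label{eq:u}
u_i=\E_{x\in U}\Big[x\prod_{l\ne i}(x\cdot z_l)\Big].
\end{equation}
The unit vector $w_i=u_i/\norm{u_i}$ is defined $\nu$-almost surely. For a unit vector $w$, let $f_w(z)=|w\cdot z|^4/2$. Given all $z_l$ with $l\ne i$, the vector $z_i$ has law $f_{w_i}\gamma$.

We need three properties of these densities. Under $f_w\gamma$, the variable $|w\cdot z|^2$ has density $s^2e^{-s}/2$, so its mean is $3$ and the mean of its logarithm is $\psi$; the component of $z$ orthogonal to $\bar w$ remains an independent standard Gaussian. Consequently, for unit vectors $w,w'$ and $\rho=|\bar w\cdot w'|$,
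\begin{align}
\KL(f_w\gamma\|\gamma)&=b,\quad\text{where } b=2\psi-\ln2=1.152\ldots,\label{eq:b}\\
\E_{f_w\gamma}|w'\cdot z|^2&=3\rho^2+(1-\rho^2)=1+2\rho^2.\label{eq:second}
\end{align}
Moreover, Wick's formula gives
\begin{equation}\label{eq:wick}
\E_\gamma f_wf_{w'}=1+4\rho^2+\rho^4\le1+5\rho^2.
\end{equation}

Let $q=j/100$. We call $A=(z_1,\ldots,z_q)$ the \emph{head} and $B=(z_{q+1},\ldots,z_j)$ the \emph{tail}. By symmetry, all the vectors $w_i$ with $i>q$ have the same conditional law given $A$. Let $w$ be drawn from this law, independently of $B$ given $A$. The next lemma says that $w$ carries little information about the tail, and yet the tail is unusually large in the direction given by $w$.

\begin{lemma}\label{lm:entropy}
We have $I(w;B)\le0.012j$ and $\E\sum_{i>q}|w\cdot z_i|^2\ge1.386j$.
\end{lemma}
\begin{proof}
By Jensen's inequality, Lemma~\ref{lm:hyper} for $p=2-h$, and Lemma~\ref{lm:Z},
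\[-h\,\E_\nu\ln|F|^2\le\ln\big(\E_{\gamma^j}|F|^{4-2h}/Z\big)\le j\big(\ln\Gamma(3-h)-\ln\Gamma(3)+2\eta\big).\]
The choice of $h$ and $\eta$ yields $\E_\nu\ln|F|^2\ge(\psi-0.0004)j$. As $Z\le2^j$, we obtain
\[\KL(\nu\|\gamma^j)=2\,\E_\nu\ln|F|^2-\ln Z\ge(b-0.001)j.\]
Let $a_i$ be the expected relative entropy, with respect to $\gamma$, of the law of $z_i$ given $z_1,\ldots,z_{i-1}$. By the chain rule, $\sum_ia_i=\KL(\nu\|\gamma^j)$. By convexity and symmetry, $a_1\le\cdots\le a_j$, and $a_j=b$ by~\eqref{eq:b}.

Let $\nu_A$ and $\nu_B$ be the laws of the head and the tail. Symmetry gives $\KL(\nu_B\|\gamma^{j-q})=\sum_{i\le j-q}a_i$, so
\[I(w;B)\le I(A;B)=\KL(\nu\|\gamma^j)-\KL(\nu_A\|\gamma^q)-\KL(\nu_B\|\gamma^{j-q})\le\sum_{i>j-q}a_i\le qb\le0.012j.\]

Next, $(q+1)(b-a_{q+1})\le\sum_i(b-a_i)\le0.001j$, and hence $a_{q+1}\ge b-0.1\ge1$. Fix $i>q$. Given $A$, the vector $z_i$ has density $\E[f_{w_i}\mid A]$ with respect to $\gamma$, and $w_i,w$ are independent and identically distributed. Put $\rho_i=|\bar w_i\cdot w|$. Applying~\eqref{eq:chi} and~\eqref{eq:wick} for each value of $A$ and averaging, we get
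\[1\le a_{q+1}\le\E\big[\E_\gamma f_{w_i}f_w\big]-1\le5\,\E\rho_i^2.\]
Given $w$ and all $z_l$ with $l\ne i$, the law of $z_i$ is still $f_{w_i}\gamma$, because $w$ and $B$ are independent given $A$. Now~\eqref{eq:second} implies $\E|w\cdot z_i|^2=1+2\,\E\rho_i^2\ge1.4$. There are $0.99j$ indices $i>q$.
\end{proof}

For a unit vector $w\in\CC^d$, let $N(w)=(\E_{x\in U}|w\cdot x|^j)^{2/j}$. By Observation~\ref{obs:cs}, $N(w)\le1$. We now show that the tail can be large in the direction given by $w$ only if $U$ is.

\begin{lemma}\label{lm:heavy}
The random vector $w$ satisfies $\E\,N(w)\ge0.06$.
\end{lemma}
\begin{proof}
First, fix a value of $w$. We have $e^{|w\cdot z|^2/4}\gamma=\frac43\gamma_w$, where $\gamma_w$ is the image of $\gamma$ under the linear map that stretches the direction $\bar w$ by $\sqrt{4/3}$. For $x,x'\in\R^d$,
\[\E_{\gamma_w}(x\cdot z)\overline{(x'\cdot z)}=\ip{x}{x'}+\tfrac13\,\overline{(w\cdot x)}\,(w\cdot x').\]
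Minkowski's inequality in $L_j(U\times U)$ thus gives
\[\E_{\gamma_w^j}|F|^2=\E_{x,x'\in U}\Big(\ip{x}{x'}+\tfrac13\,\overline{(w\cdot x)}\,(w\cdot x')\Big)^j\le\big(1+\tfrac13N(w)\big)^j.\]
A linear change of variables preserves multilinearity, so Lemma~\ref{lm:hyper} holds for $\gamma_w$ as well. Together with Lemma~\ref{lm:Z}, it implies
\[\E_\nu\exp\Big(\tfrac14\sum_{i=1}^j|w\cdot z_i|^2\Big)=\frac{(4/3)^j}{Z}\,\E_{\gamma_w^j}|F|^4\le\big(\tfrac43\big)^je^{2\eta j}\big(1+\tfrac13N(w)\big)^{2j}.\]
The same bound holds with the sum restricted to $i>q$. Apply~\eqref{eq:dv} with $\Phi=\frac14\sum_{i>q}|w\cdot z_i|^2$, with $\mu$ the law of $B$ given $w$, and with $\mu'=\nu_B$. Averaging over $w$, we obtain
\[\tfrac14\,\E\sum_{i>q}|w\cdot z_i|^2\le I(w;B)+j\big(\ln\tfrac43+2\eta+\tfrac23\,\E\,N(w)\big).\]
By Lemma~\ref{lm:entropy}, $0.3465\le0.012+0.288+0.0002+\frac23\,\E\,N(w)$, and the claim follows.
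\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:inverse}]
Let $\mathcal{G}$ be the event that $u_j\ne0$ and $N(w_j)\ge0.03$. The vectors $w$ and $w_j$ have the same law and $N\le1$, so Lemma~\ref{lm:heavy} gives $\nu(\mathcal{G})\ge0.03$. By the Cauchy--Schwarz inequality and Lemma~\ref{lm:hyper},
\[\nu(\mathcal{G})^2\le\gamma^j(\mathcal{G})\cdot\E_{\gamma^j}|F|^8/Z^2\le24^j\,\gamma^j(\mathcal{G}).\]
Hence, $\mathcal{G}$ has probability $2^{-\Oh(j)}$ for \emph{independent} Gaussian vectors. The algorithm draws $z_1,\ldots,z_{j-1}$ from $\gamma$, computes $u_j$ from~\eqref{eq:u}, and repeats until $\mathcal{G}$ holds. One attempt takes $\Oh(jd\,|U|)$ time. By the triangle inequality in $L_j(U)$, either $v=\operatorname{Re}w_j$ or $v=\operatorname{Im}w_j$ then satisfies $(\E\ip{v}{x}^j)^{2/j}\ge0.03/4>1/150$. Since $\norm{v}\le1$, normalising $v$ preserves this inequality.
\end{proof}

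\section{\texorpdfstring{\CP}{Closest Pair}}\label{sec:cp}
Theorems~\ref{th:cp} and~\ref{th:strings} both follow from an algorithm that lists close pairs in a union of small packings.

\begin{theorem}\label{th:list}
Let $r>0$, and let $m$ be an integer with $2\le m\le n^{1/10}$. Suppose that we are given $\Oh(n/m)$ groups of points in $\R^d$, each $r$-separated and of size at most $m$. Then $\Oh(n^2m^{-\delta})$ pairs of points are at distance at most $r$, where $\delta=\Omega(1/\log(2+d/\log m))$. With high probability, all of them can be listed in $\tOh(d\cdot n^2m^{-\delta})$ time.
\end{theorem}

We give the proof in Section~\ref{sec:list}, after deriving the main results.

\begin{proof}[Proof of Theorem~\ref{th:cp}]
Split the points arbitrarily into groups of size $m=\lfloor n^{1/10}\rfloor$, the last of which may be smaller. In $\Oh(dnm)$ time, compute the smallest distance $r$ between two points of the same group. If $r=0$, we are done. Otherwise, the groups are $r$-separated, and a closest pair is among the pairs listed by Theorem~\ref{th:list}. For the second part, we first reduce the dimension to $\Oh(\eps^{-2}\log n)$ by a Johnson--Lindenstrauss projection~\cite{JL}, which has distortion at most $1+\eps$ with high probability.
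\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:strings}]
Let $\ell^*$ be the optimal length for $k$ mismatches, and put $r=\sqrt{(1+\eps)k}$. We describe a test for a given length $\ell$ such that, with high probability:
\begin{enumerate}[(a)]
\item If $\ell\le\ell^*$, then the answer is YES;
\item If $\ell\ge\ell^*$ and the answer is YES, then it comes with a \emph{witness}, that is, an admissible pair of length-$\ell$ substrings at Hamming distance at most $(1+\eps)k$.
\end{enumerate}
We regard $0$ as answered YES with a trivial witness, and lengths for which no admissible pair exists as answered NO. Binary search finds, using $\Oh(\log n)$ tests, a length $\ell$ answered YES such that $\ell+1$ is answered NO. By~(a), $\ell\ge\ell^*$, and by~(b), we have a witness to return.

The test starts by computing the sketches of Lemma~\ref{lm:sketch}. Substrings with at most $k$ mismatches have sketches at distance at most $r$, and any admissible pair of sketches at distance at most $r$ gives a witness. For one string, it thus suffices to compute a closest pair of sketches by Theorem~\ref{th:cp} and to compare its distance with $r$.

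For two strings, let $m=\lfloor n^{\beta/10}\rfloor$. Place the sketches from $X$ in $n$ slots by a uniformly random injection, and cut the slots into groups of $m$ consecutive ones. Do the same, separately, for $Y$. Call a sketch \emph{bad} if its group contains another sketch at distance less than $r$. Suppose that $\ell\ge\ell^*$. Truncating two substrings to length $\ell^*$ does not increase their distance, so at most $n^{2-\beta}$ pairs of sketches from the same string are at distance less than $r$. Each pair shares a group with probability at most $m/n$. Hence, with probability at least $\frac12$, there are at most $4mn^{1-\beta}$ bad sketches.

We make $\Oh(\log n)$ attempts to obtain such a partition, each in $\Oh(dnm)$ time. If all of them fail, we answer YES without a witness, which is consistent with (a) and~(b). Otherwise, we compare the bad sketches with all the others directly, in $\Oh(dn^{2-0.9\beta})$ time, and we apply Theorem~\ref{th:list} to what remains of the groups. We answer YES if this reveals a sketch from $X$ and a sketch from $Y$ at distance at most $r$. Since $d/\log m=\Oh(\eps^{-2})$ for constant $\beta$, the running time is as claimed.
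\end{proof}

\subsection{Proof of Theorem~\ref{th:list}}\label{sec:list}
We scale the input so that $r=\sqrt2$, and we call a pair \emph{close} if its distance is at most $\sqrt2$. Let $\kappa>0$ be a small absolute constant, and let $t$ be the largest positive multiple of $100$ such that
\[\Lambda^t\le m^\kappa,\qquad\text{where }\Lambda=2+d/t.\]
If there is no such number, we put $t=0$. Let $\lambda=\log(2+d/\log m)$. The function $s\mapsto s\log(2+d/s)$ is increasing. At $s=\kappa'\log m/\lambda$ with $\kappa'\le1$, we have $2+d/s\le4^\lambda/\kappa'$, so its value is at most $\kappa'(2+\log(1/\kappa'))\log m$, which is below $\kappa\log m$ for a small constant $\kappa'$. Therefore, $t+100=\Omega(\log m/\lambda)$, and it suffices to prove the theorem with $2^{-t}$ in place of $m^{-\delta}$.

For $t=0$ we compare all pairs, so assume $t\ge100$. Several quantities below are bounded by $\Lambda^{\Oh(t)}$, with hidden constants that do not depend on $\kappa$. We fix $\kappa$ so that each of them is at most $m^{1/100}$. In particular, $2^t\le m^{1/100}$ and $d\le\Lambda^t\le m^{1/100}$.

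\begin{definition}\label{def:cluster}
A set $U$ is a \emph{cluster} with \emph{centre} $o\in\R^d$ and \emph{excess} $\tau>0$ if
\[|U|\ge m^{1/4},\qquad\norm{x-o}^2\ge1+\tau/2\ \text{ for all }x\in U,\qquad M_t(U-o)\le\tau/32.\]
\end{definition}

We first show that two clusters can be compared quickly, regardless of their relative position.

\begin{lemma}\label{lm:join}
For clusters $U,V$, there are at most $3\cdot2^{-t}|U||V|$ close pairs in $U\times V$. Given the centres and the excesses, they can be listed in $\tOh(d\cdot2^{-t}|U||V|)$ time.
\end{lemma}
\begin{proof}
Let $o,o'$ be the centres and $\tau,\tau'$ the excesses. For $x\in U$ and $y\in V$, write $\hat x=(x-o)/\sqrt\tau$ and $\hat y=(y-o')/\sqrt{\tau'}$. Both rescaled sets have $M_t\le1/32$. Choose a unit vector $v$ such that $o-o'$ is a multiple of $v$. Call $x$ \emph{exceptional} if $\ip{v}{\hat x}^2>1/8$, and likewise for $y$. By Observation~\ref{obs:cs} and Markov's inequality, the fraction of exceptional points in either cluster is at most $(8/32)^{t/2}=2^{-t}$. We check all pairs that involve them directly.

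Let $x,y$ be non-exceptional, and put $\Delta=(x-o)-(y-o')$. The vectors $x-y$ and $\Delta$ differ by a multiple of $v$, and $\ip{v}{\Delta}^2\le(\sqrt\tau+\sqrt{\tau'})^2/8\le(\tau+\tau')/4$. Hence,
\[\norm{x-y}^2\ge\norm{\Delta}^2-\ip{v}{\Delta}^2\ge2+\frac{\tau+\tau'}4-2\sqrt{\tau\tau'}\,\ip{\hat x}{\hat y}.\]
If the pair is close, then $\ip{\hat x}{\hat y}\ge(\tau+\tau')/(8\sqrt{\tau\tau'})\ge1/4$.

Split each cluster into blocks of $2^t$ points, the last of which may be smaller. For blocks $U'\subseteq U$ and $V'\subseteq V$, define
\[S(U',V')=\sum_{x\in U',\,y\in V'}\ip{\hat x}{\hat y}^t=\sum_{|\alpha|=t}\binom{t}{\alpha}\Big(\sum_{x\in U'}\hat x^\alpha\Big)\Big(\sum_{y\in V'}\hat y^\alpha\Big),\]
where $\alpha$ ranges over the $D=\binom{d+t-1}{t}\le(e\Lambda)^t\le m^{1/100}$ monomials of degree $t$. These values are the entries of a matrix product with inner dimension $D$. Building the two matrices takes $\Oh((|U|+|V|)Dt)=\tOh(2^{-t}|U||V|)$ time. Each cluster has at least $m^{0.24}\ge D^{10}$ blocks, so the multiplication takes $\tOh(4^{-t}|U||V|)$ time.

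As $t$ is even, all terms $\ip{\hat x}{\hat y}^t$ are non-negative. Thus, if $U'\times V'$ contains a close pair of non-exceptional points, then $S(U',V')\ge4^{-t}$. By Observation~\ref{obs:cs}, the sum of all values $S(U',V')$ is at most $32^{-t}|U||V|$, so at most $8^{-t}|U||V|$ of them reach this threshold. For each of those, we check the at most $4^t$ pairs in $U'\times V'$. In total, we check at most $3\cdot2^{-t}|U||V|$ pairs.
\end{proof}

Next, we find a cluster in any crowded ball. Let $\theta=1/9600$ and $L=\lceil\log_{1+\eta}64\rceil$, where $\eta$ is the constant of Theorem~\ref{th:inverse}. See Algorithm~\ref{alg:cluster}.

\begin{algorithm}[ht]
\caption{Finding a cluster in a set $U$ that lies within distance $80$ of a point $o$}
\label{alg:cluster}
\begin{algorithmic}[1]
\State $\tau\gets6400$
\Loop
  \State $U_{\mathrm{in}}\gets\{x\in U:\norm{x-o}^2\le1+\tau/2\}$
  \If{$|U_{\mathrm{in}}|\ge|U|/2$}
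    \State $U\gets U_{\mathrm{in}}$ \label{ln:inner}
  \Else
    \State $U\gets U\setminus U_{\mathrm{in}}$ \label{ln:outer}
    \If{$M_t(U-o)\le\tau/32$} \Return $(U,o,\tau)$ \label{ln:return}
    \EndIf
    \State Find $j\in\{t,2t,4t,\ldots,2^{L-1}t\}$ with $M_{2j}(U-o)\le(1+\eta)M_j(U-o)$ \label{ln:j}
    \State Compute $v$ by applying Theorem~\ref{th:inverse} to $U-o$ and $j$
    \State Choose the sign of $v$ that makes $C=\{x\in U:\ip{v}{x-o}\ge\sqrt{\theta\tau}\}$ larger
    \State $U\gets C$, $o\gets o+\sqrt{\theta\tau}\,v$ \label{ln:move}
  \EndIf
  \State $\tau\gets(1-\theta)\tau$
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lm:cluster}
Let $U$ be a $\sqrt2$-separated set with $\sqrt m\le|U|\le m$ that lies within distance $80$ of a given point $o$. Algorithm~\ref{alg:cluster} returns a cluster contained in $U$ in $\Oh(m^3)$ expected time.
\end{lemma}
\begin{proof}
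We prove by induction that each iteration starts with
\[\norm{x-o}^2\le1+\tau\ \text{ for all }x\in U,\qquad\tau\ge1/(40\sqrt\Lambda),\]
and that it keeps a $2^{-\Oh(t)}$ fraction of $U$. Both conditions hold initially. Consider an iteration that starts with both of them satisfied.

Since $\tau$ decreases geometrically, there were $\Oh(\log\Lambda)$ earlier iterations. Hence, at the start of the iteration and also after Line~\ref{ln:outer}, we have $|U|\ge\sqrt m\,\Lambda^{-\Oh(t)}\ge m^{1/4}$. In particular, a set returned in Line~\ref{ln:return} is a cluster. Moreover, $(1+1/\tau)^{2^Lt+1}=\Lambda^{\Oh(t)}\le m^{1/4}$, so at both of these moments Lemma~\ref{lm:packing} gives
\begin{equation}\label{eq:sandwich}
1/(10\sqrt\Lambda)\le M_t(U-o)\le M_{2^Lt}(U-o)\le2\tau.
\end{equation}
It follows that $(1-\theta)\tau\ge1/(40\sqrt\Lambda)$, as required for the next iteration. If Line~\ref{ln:inner} is executed, the other claims are immediate.

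Suppose that we reach Line~\ref{ln:j}. Then $M_t(U-o)>\tau/32$, so $M_{2^Lt}(U-o)<64M_t(U-o)$ by~\eqref{eq:sandwich}. As $(1+\eta)^L\ge64$, a suitable $j$ exists. Let $\xi=\ip{v}{x-o}^j$ for a uniformly random $x\in U$. Theorem~\ref{th:inverse}, Observation~\ref{obs:cs}, and~\eqref{eq:sandwich} yield
\[\E\,\xi\ge(\tau/4800)^{j/2}=(2\theta\tau)^{j/2},\qquad\E\,\xi^2\le M_{2j}(U-o)^j\le(2\tau)^j.\]
By the Paley--Zygmund inequality, $\xi\ge\frac12\E\,\xi\ge(\theta\tau)^{j/2}$ holds with probability at least $\theta^j/4$. Thus, $|C|\ge\theta^j|U|/8=2^{-\Oh(t)}|U|$. Each $x\in C$ satisfies
\[\norm{x-o-\sqrt{\theta\tau}\,v}^2=\norm{x-o}^2-2\sqrt{\theta\tau}\,\ip{v}{x-o}+\theta\tau\le1+(1-\theta)\tau,\]
which completes the induction.

The lower bound on $\tau$ forces the algorithm to return within $\Oh(\log\Lambda)$ iterations. Each of them takes $\Oh(m^2(d+t))+2^{\Oh(t)}dm$ expected time, and the total is $\Oh(m^3)$.
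\end{proof}

Points that do not lie in crowded balls are easy to handle by the hash functions of Datar et al.~\cite{DIIM}.

\begin{lemma}\label{lm:sparse}
Let $R,Q$ be sets of at most $m$ points each, such that every ball of radius $80$ centred in $R$ contains fewer than $\sqrt m$ points of $R$. There are at most $m^{1.5}$ close pairs in $R\times Q$, and with high probability they can be listed in $\tOh(d\cdot m^{1.6})$ time.
\end{lemma}
\begin{proof}
By the triangle inequality, each $y\in Q$ has fewer than $\sqrt m$ points of $R$ within distance $40$, which proves the first claim. Consider the map $x\mapsto\lfloor\ip{g}{x}/20+s\rfloor$, where $g$ is a standard real Gaussian vector and $s$ is uniform in $[0,1)$. It separates a close pair with probability at most $\sqrt2/20<0.1$. A pair at distance more than $40$ collides with probability at most $\Pr[|g_1|\le\frac12]<\frac12$. For a concatenation of $\lceil\frac12\log m\rceil$ independent maps, a close pair therefore collides with probability $\Omega(m^{-0.1})$, and the expected number of collisions in $R\times Q$ is at most $2m^{1.5}$. We find the collisions by sorting, check each of them, and repeat this $\Oh(m^{0.1}\log n)$ times.
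\end{proof}

We can now complete the proof of Theorem~\ref{th:list}. We process each group separately, starting with $R$ equal to the whole group. As long as some ball of radius $80$ centred in $R$ contains at least $\sqrt m$ points of $R$, we apply Lemma~\ref{lm:cluster} to these points and remove the resulting cluster from $R$. In $\Oh(m^4)$ expected time, this partitions the group into clusters and a remainder that satisfies the assumption of Lemma~\ref{lm:sparse}. Within the same time, we check all pairs inside the group.

For every two groups, we apply Lemma~\ref{lm:join} to all pairs of clusters, one from each group, and Lemma~\ref{lm:sparse} to the remainder of each group and the whole of the other one. This covers all pairs of points across the two groups. As $m^{1.6}\le2^{-t}m^2$, it takes $\tOh(d\cdot2^{-t}m^2)$ time and yields $\Oh(2^{-t}m^2)$ close pairs. Summing up, there are $\Oh(nm+2^{-t}n^2)=\Oh(2^{-t}n^2)$ close pairs, and the total time is $\Oh(nm^3)+\tOh(d\cdot2^{-t}n^2)=\tOh(d\cdot2^{-t}n^2)$. \qed

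\section{Proof of Fact~\ref{fact:lower}}\label{sec:lower}
We use the Reed--Solomon gadget of Karthik and Manurangsi~\cite{KM} and only adjust the parameters. Encode the bits of the vectors in the first set by $0\mapsto011$, $1\mapsto000$, and those in the second set by $0\mapsto001$, $1\mapsto111$. Two vectors from different sets are then at Hamming distance $q$ if they are orthogonal, and at a larger distance otherwise.

Let $K=\lceil\log_qn\rceil\le q$. By two independent uniformly random injections, assign polynomials over $\mathbb{F}_q$ of degree less than $K$ to the first set, and monic polynomials of degree $K$ to the second set. Append to each encoded vector $q$ copies of the characteristic vector of the graph of its polynomial, viewed as a subset of $\mathbb{F}_q^2$. The dimension becomes $q^3+3q$. If two polynomials agree at exactly $a$ arguments, the appended parts are at distance $2q(q-a)$.

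Within one set we have $a\le K-1$, and across the sets we have $a\le K$. Hence, two points are at Hamming distance at most $q+2q(q-K)$ if and only if they come from orthogonal vectors of different sets and $a=K$. For a fixed orthogonal pair, the difference of the polynomials is a uniformly random monic polynomial of degree $K$. It has $K$ distinct roots with probability $\binom qK/q^K\ge K^{-K}$. Consequently, $\Oh(K^K)=n^{\Oh(\log\log n/\log q)}$ independent instances suffice. \qed

\end{document}
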